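\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\textit{\roman*})}
\newcommand{\R}{\mathbb R}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\cv}{\mathrm{cv}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\bv}{\mathbf v}
\newcommand{\poly}{n^{O(1)}}
\newcommand{\ipoly}{n^{-O(1)}}
\newcommand{\jt}{\langle t\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
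\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Failure of scattering for short range NLS]{Failure of scattering for short range defocusing Schr\"odinger equations in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing equation $i\partial_tu+\Delta u=|u|^{p-1}u$ in dimension $d\in\{2,3\}$. For every $p\in(1+\frac2d,1+\frac4d)$ we construct arbitrarily small data in $H^1$ whose solution does not scatter in $L^2$: most of its mass remains in a ball of radius $t^\beta$ with $\beta<1$. Asymptotic completeness therefore fails, in $L^2$ and in the energy space, on the whole short range mass subcritical interval. In particular, the weights and the randomisations used in the known scattering theorems cannot simply be removed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

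\section{Introduction}

This article is about the large time behaviour of the solutions to
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\Delta u=|u|^{p-1}u,\qquad u(0)=u_0\in L^2(\R^d).
\end{equation}
The mass and the energy
\[
\|u(t)\|_{L^2}^2\qquad\text{and}\qquad \frac12\|\nabla u(t)\|_{L^2}^2+\frac1{p+1}\|u(t)\|_{L^{p+1}}^{p+1}
\]
do not depend on time, and $\lambda^{\frac2{p-1}}u(\lambda^2t,\lambda x)$ is a solution whenever $u$ is. This scaling preserves the mass when $p=1+\frac4d$. Below this power the equation is globally well-posed in $L^2$ and in $H^1$, see~\cite{Caz}. A solution \emph{scatters} if $\|u(t)-e^{it\Delta}u_+\|_{L^2}\to0$ as $t\to+\infty$ for some $u_+\in L^2$.

For a solution which decays like a free wave, the potential $|u|^{p-1}$ is integrable in time as soon as $p>1+\frac2d$. This suggests that every solution should scatter in the \emph{short range} interval
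\begin{equation}\label{range}
1+\frac2d<p<1+\frac4d .
\end{equation}
We prove that in dimensions two and three this is false for each of these powers.

\subsection{Earlier work} The deterministic results can be summarised as follows. Here $\Sigma=\{f\in H^1,\ xf\in L^2\}$.

\begin{theorem}[Known results]\label{known} Let $d\ge2$.
\begin{enumerate}
\item If $1<p\le1+\frac2d$, no non-zero solution with data in $\Sigma$ scatters \cite{Barab}.
\item If $p=1+\frac4d$, all $L^2$ solutions scatter \cite{Dod3,Dod2}. If $1+\frac4d<p<1+\frac4{d-2}$, all $H^1$ solutions scatter \cite{GV,Nak}.
\item Under \eqref{range}, solutions with data in $\Sigma$ scatter \cite{TY}, and the convergence holds in $H^1$ \cite{BGTV}. For convergence in $L^2$ it is enough that $\langle x\rangle u_0\in L^2$ \cite{HO}, or that $\langle x\rangle^su_0\in L^2$ with $s>\frac{14}{15}$ when $d=3$ \cite{SW}.
\end{enumerate}
\end{theorem}

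Without decay assumptions, scattering in the range \eqref{range} has been reached by probabilistic methods. Burq and Thomann~\cite{BT} for $d=1$, and Latocca~\cite{Lat} for radial data and $2\le d\le10$, proved it almost surely for a Gaussian measure living just below $L^2$. Shen and Wu~\cite{SW} proved it for a suitable randomisation of any $L^2$ function. The deterministic question behind these works is raised in the introduction of~\cite{Lat}, which was our starting point. To our knowledge it has remained open, even for small data in $H^1$. Lee~\cite{Lee} showed that the scattering map lacks smoothness in the $L^2$ topology, but this does not produce a solution that fails to scatter.

Waves which spread more slowly than free waves are known in other settings. For linear equations with time dependent potentials the failure of completeness goes back to Yafaev~\cite{Yaf}. Such \emph{weakly localised} waves are allowed by the asymptotic decomposition of Liu and Soffer~\cite{LS}, and Soffer~\cite{Sof} recently constructed one for a specially designed focusing nonlinearity. Equation \eqref{NLS} has neither an external potential nor an attractive term.

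\subsection{Notation} We set $F(z)=|z|^{p-1}z$ and denote by $DF$ its real differential. We write
\[
\gamma=\frac{d(p-1)}2\in(1,2).
\]
For $d\le3$ we have $\frac53<p<3$, so $F$ is locally of H\"older class $C^{5/3}=C^{1,2/3}$. For $x\in\R^d$ we put $x'=(x_2,\dots,x_d)$, and $|x'|$ is the maximum norm. Conditions on $x_3$ are void when $d=2$. Mollifiers are smooth, even, non-negative and compactly supported.

The construction involves a small parameter $\varepsilon>0$ and an index $n\ge n_0$. Exponents denoted by $C,c>0$ depend only on $d$ and $p$, \emph{and not on $\varepsilon$}. The exponent in $\poly$, and multiplicative constants, may depend on $\varepsilon$ but not on $n$. We first take $\varepsilon$ small and then $n_0$ large.

\subsection{Main result}

\begin{theorem}[Failure of scattering]\label{main}
Let $d\in\{2,3\}$ and $p\in(1+\frac2d,1+\frac4d)$. Let $\beta\in(\frac{2}{d(p-1)},1)$ and $\eta\in(0,1)$. There exists $u_0\in H^1(\R^d)$ with $0<\|u_0\|_{H^1}<\eta$ such that the solution to \eqref{NLS} satisfies
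\begin{equation}\label{trapped}
\liminf_{t\to+\infty}\int_{|x|\le t^\beta}|u(t,x)|^2\,dx\ge(1-\eta)\|u_0\|_{L^2}^2 .
\end{equation}
In particular $u$ does not scatter: for every $u_+\in L^2$,
\[
\liminf_{t\to+\infty}\|u(t)-e^{it\Delta}u_+\|_{L^2}^2\ge(1-\eta)\|u_0\|_{L^2}^2 .
\]
\end{theorem}

\begin{remark}
The theorem covers the quadratic equation $i\partial_tu+\Delta u=|u|u$ on $\R^3$. Together with Theorem~\ref{known}, it shows that for $d\in\{2,3\}$ and an energy subcritical power, all $H^1$ solutions scatter if and only if $p\ge1+\frac4d$.
\end{remark}

\begin{remark}
The trapped mass is not a soliton, since $\|u(t)\|_{L^{p+1}}\to0$ for every $H^1$ solution~\cite{Vis}. It is a weakly localised wave.
\end{remark}

\begin{remark}
Our data are not radial, and we do not settle the radial case or the other dimensions. We use $d\ge2$ to move one auxiliary wave transversally to the others. We use $d\le3$ because $F$ has limited smoothness, which limits the accuracy of our approximate solution, see~\eqref{threshold}.
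\end{remark}

\subsection{Strategy of the proof and organisation of the paper}

\subsubsection{Braking an expanding wave} Most of the mass is carried by a flat wave packet, the \emph{core}, which expands at constant speed. At a time $t_n$, when it has radius $R_n$ and still feels the nonlinearity, it collides with auxiliary waves of total mass $O(n^{-2})$. These are part of the initial data and come from far away. The collision transfers nearly all of the core to a new phase, which expands much more slowly. Repeating this forever keeps the radius close to $t^{1/\gamma}$.

The collision is described by multiphase weakly nonlinear geometric optics, for which we refer to~\cite{CDS}. As in~\cite{CKSTT}, the frequencies are chosen so that only prescribed resonances occur. Two difficulties are specific to our problem. A small mass has to absorb the outward momentum of the whole core, so it is used $n^4$ times in a row, along a ladder of resonances. Moreover the curved phases that we need are not exactly resonant. We use resonances of high order, which are present because $\frac{p+1}2$ is not an integer, and which leave enough freedom to match the phases to high order.

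\subsubsection{Steering the collision} Two further waves keep their modulus during the collision. Rapid modulations of these moduli switch the resonances on and off, in the manner of the oscillating controls of control theory (see for instance~\cite{AS}). To obtain an exactly flat new core we prescribe it, and solve the amplitude equations in a spacelike direction. This exchange of time and space is classical in the control of hyperbolic systems~\cite{Li}.

\subsubsection{Finding a true solution} We solve up to a large time and use compactness, as in~\cite{Merle}. Between two collisions the core strongly amplifies the low frequencies of a perturbation, and these losses must not accumulate. We therefore solve for the high frequencies backward in time, where a normal form shows that they are not amplified. The low frequencies are solved for forward in time, and each collision moves them out of the core.

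\subsubsection{Organisation of the paper} Section~\ref{secSetup} introduces the scales and the resonances. The collision is built in Section~\ref{secColl} and the approximate solution in Section~\ref{secApp}. Section~\ref{secLin} treats the linearised equation, and Section~\ref{secEnd} proves Theorem~\ref{main}. Appendix~\ref{appVel} contains the choice of the velocities.

\section{Scales, beams and resonances}\label{secSetup}

After a dilation in $x$, the equation reads $i\partial_tu+\frac12\Delta u=F(u)$.

\subsection{Scales} Fix an integer $N\ge4/\varepsilon$. With an exponent $\mathsf a=\mathsf a(N)$ to be chosen in Lemma~\ref{model}, set
\begin{gather*}
R_n=e^{(1+\varepsilon)^n},\qquad B_n=R_n^\varepsilon=\frac{R_{n+1}}{R_n},\qquad K_n=n^{\mathsf a},\qquad \tau_n=K_nR_n^\gamma,\\
t_n=B_n\tau_n,\qquad V_n=\frac{R_n}{\tau_n},\qquad h_n=\frac{\tau_n}{R_n^2},\qquad \delta_n=h_n^{4/5}.
\end{gather*}
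We omit the index $n$ when it is fixed. Since $1<\gamma<2$ we have $R_n^{-1}\le h_n\le R_n^{-c}$ and $V_{n+1}\le B_n^{1-\gamma}V_n$. We constantly use the hierarchy
\[
\exp(\poly)\le B_n^{c},\qquad B_n^C\le h_n^{-c},
\]
and the fact that $B_{n+j}\le B_n^2$ for $j\le C$. As $d\le3$,
\begin{equation}\label{threshold}
\delta h^{-d/4}\le h^{1/20}.
\end{equation}

The centre of the core will follow a continuous path $x_*(t)$ with constant velocity $\xi_n$ on $[t_n,t_{n+1}]$. \emph{Frame $n$} is obtained by moving the origin to $(t_n,x_*(t_n))$, applying the Galilean transform of velocity $\xi_n$, and taking $\tau_n$, $R_n$, $R_n^{-d/2}$ as units of time, length and amplitude. In this frame the equation is
\[
\cL u=KF(u),\qquad \cL=i\partial_t+\frac h2\Delta .
\]
The $L^2$ norm of a solution and the $L^1L^2$ norm of a source term are the same in all frames. The original time $0$ is the time $-B$ of frame $n$.

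\subsection{Beams} In frame $n$, let $\phi$ solve the eikonal equation
\[
\partial_t\phi+\tfrac12|\nabla\phi|^2=0,\qquad \phi(0,y)=\bv\cdot y+\sigma^{-1}Q(\sigma y),
\]
where $\sigma>0$ and $Q$ is uniformly convex with $Q(0)=0$, $\nabla Q(0)=0$. The ray with \emph{label} $y$ is $x=y+t\bv+t\nabla Q(\sigma y)$. Let $J=\det(I+t\sigma Q'')$ and $G=(I+t\sigma Q'')^{-2}$. The map $(\cU f)(x)=J^{-1/2}f(y)e^{i\phi(t,x)/h}$ is unitary on $L^2$. We call $f$ the \emph{profile} of $\cU f$, and also of its amplitude $J^{-1/2}f$. One has
\[
\cL\,\cU f=\cU(i\partial_tf-hAf),\qquad A=-\tfrac12\nabla\cdot G\nabla+\text{a real potential}.
\]
A \emph{beam} is a function
\begin{equation}\label{beam}
\cU f,\qquad f=f_0\,e^{-i\Theta|f_0|^{p-1}},\qquad \dot\Theta=KJ^{-\frac{p-1}2}.
\end{equation}
It solves the equation except for the term $hAf$. For all our beams $f_0$ will have support of diameter $\poly$, with $|f_0|\le\poly$ and $\|f_0\|_{C^{5/3}}\le B^C$. Moreover $I+t\sigma Q''\ge\max(\frac13,B^{-C}\jt)$ during their lifetime, so that
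\begin{equation}\label{decay}
|\dot\Theta|\le B^C\jt^{-\gamma},\qquad |\text{coefficients of }A|\le B^C\jt^{-2}.
\end{equation}
The same bounds hold for the $y$-derivatives of any fixed order.

\subsection{Velocities} Put $L=n^4$ and $m=n^{-2}$. The waves of the $n$-th collision, or \emph{modes}, are indexed by
\[
\cA=\{\inn,\out,\cv,\sw\}\cup\{(l,j),\ 0\le l\le L,\ 0\le j\le N+1\}.
\]
The modes $\inn$ and $\out$ are the old and the new core. The modes $\cv$ and $\sw$, called the \emph{cover} and the \emph{switch}, steer the collision. The mode $(l,j)$ has \emph{level} $l$ and \emph{class} $j$. With $(e_\alpha)$ the canonical basis of $\mathbb Z^\cA$, let $\Gamma$ be the group generated by
\[
r_l=e_\out-e_\inn+\sum_{j=0}^{N+1}(e_{l,j}-e_{l-1,j}),\qquad1\le l\le L .
\]
\emph{Every non-zero $r\in\Gamma$ has at least two non-zero entries in each class.} A vector $\mu\in\mathbb Z^\cA$ with $\sum\mu_\alpha=1$ is called \emph{resonant} if $\mu\in e_\alpha+\Gamma$ for some $\alpha$, which is then unique. We write $|\mu|=\sum|\mu_\alpha|$.

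The core will be a sheared box, with shear $\kappa_n\in[n^{\mathsf b},n^{\mathsf b}+1]$. The exponent $\mathsf b=\mathsf b(N)\ge2$ is fixed in Section~\ref{secColl}.

\begin{lemma}\label{vel}
Given $\kappa_n$, there exist $\kappa_{n+1}$ and velocities $\bv_\alpha=v_\alpha\mathbf e_1$ for $\alpha\neq\cv$, and $\bv_\cv=v_\cv\mathbf e_1+\nu\mathbf e_2$, with the following properties.
\begin{enumerate}
\item $v_\out=0$, $\ v_\inn,v_{l,0}\in[L^{-4},2L^{-4}]$, $\ |v_{l,j}-j|\le1/L$, $\ v_\sw\in[N+2,N+3]$, and
\[
\nu=\frac{v_\inn}{\kappa_{n+1}-\kappa_n},\qquad v_\cv=\kappa_{n+1}\nu\in[L^{-4},1].
\]
\item $\sum r_\alpha v_\alpha=\sum r_\alpha v_\alpha^2=0$ for all $r\in\Gamma$.
\item The numbers $v_\alpha$, $\alpha\ne\cv$, are $\ipoly$ apart, with an exponent independent of $\mathsf b$.
\item If $\mu$ is not resonant and $|\mu|\le e^n$, then $\big||\sum\mu_\alpha\bv_\alpha|^2-\sum\mu_\alpha|\bv_\alpha|^2\big|\ge\exp(-\poly)$.
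\end{enumerate}
\end{lemma}

This is proved in Appendix~\ref{appVel}.

\subsection{Phases} The expansion rates of the core before and after the collision are
\[
\sigma=\frac{\tau_n(1-B_{n-1}^{-1})}{t_n-t_{n-1}}\in\Big[\frac1{2B},\frac1B\Big],\qquad \sigma'=\frac{\tau_n(B_n-1)}{t_{n+1}-t_n}\in[B^{-3},2B^{-\gamma}].
\]
They are chosen so that its size grows linearly from $R_n$ to $R_{n+1}$ on $[t_n,t_{n+1}]$. Let $\Psi_\alpha$ solve the eikonal equation with data $\bv_\alpha\cdot y+Q_\alpha(y)$, where
\[
Q_\inn=\frac{|y|^2}2,\qquad Q_\out=\frac{\sigma'}\sigma\frac{|y|^2}2,\qquad Q_{l,0}=\Big(l+\frac12\Big)\frac{|y|^2}2,\qquad Q_{0,j}=Q_\cv=Q_\sw=\frac{|y|^2}4 .
\]
Thus the expansion taken from the core accumulates in class $0$.

\begin{lemma}\label{phases}
For $l,j\ge1$ there exist $Q_{l,j}$ with $\frac13\le Q_{l,j}''\le\frac23$, and higher derivatives of size $\poly$, such that $|r_l\cdot\Psi(t,x)|\le\poly|(t,x)|^{N+1}$ for $|(t,x)|\le\ipoly$.
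\end{lemma}

\begin{proof}
For each $l$ we must arrange that
\begin{equation}\label{match}
\sum_j\Psi_{l,j}=\sum_j\Psi_{0,j}+l(\Psi_\inn-\Psi_\out)
\end{equation}
up to order $N$ at the origin. Orders $0$ and $1$ follow from Lemma~\ref{vel}~(\textit{ii}). For $k\ge2$, the part of degree $k$ of $\Psi_\alpha$ is $Q_\alpha^{(k)}(x-t\bv_\alpha)$ plus a polynomial determined by the parts $Q_\alpha^{(i)}$, $i<k$. By Vandermonde's determinant, the $N+1$ powers $(x_1-v_{l,j}t)^i$, $j\ge1$, span the forms of degree $i\le N$ in $(t,x_1)$, with bounds depending only on $N$. Multiplying by monomials in $x'$, we can solve \eqref{match} for the $Q^{(k)}_{l,j}$, $j\ge1$, successively for $k=2,\dots,N$. The coefficients have size $\poly$.

In degree $2$, the choice $|y|^2/4$ satisfies \eqref{match} up to $O(1/L)$, by Lemma~\ref{vel}~(\textit{i}) and the definition of $Q_{l,0}$. Hence $Q_{l,j}^{(2)}=|y|^2/4+O(1/L)$. It remains to cut off the terms of higher degree at $|y|=\ipoly$.
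\end{proof}

Let $O_n$ be the rotation of angle $\theta_n=B_n^{-(\gamma-1)/4}$ in the plane $(x_1,x_2)$. Its only purpose is to prevent waves of different collisions from meeting. We set
\[
\phi_\alpha(t,x)=\sigma^{-1}\Psi_\alpha(\sigma t,\sigma O_n^{-1}x).
\]
Since $\sigma^N\le h^4$, for $|t|,|x|\le\poly$ we have
\begin{equation}\label{almost}
|r_l\cdot\phi|\le h^3,\qquad|\nabla\phi_\alpha-\bv_\alpha|+|\nabla^2\phi_\alpha|\le B^{-c}.
\end{equation}
We define the path $x_*$ by $x_*(t_{n_0})=0$, $\ \xi_{n-1}=\xi_n+V_nO_n\bv_\inn$ and $\xi_n\to0$. Then $\phi_\out$ in frame $n$ and $\phi_\inn$ in frame $n+1$ describe the same phase up to a constant, with the same labels.

\subsection{The resonant system} For $a\in\mathbb C^\cA$, let $F_\mu(a)$ and $P_\mu(a)$ be the Fourier coefficients of
\[
\vartheta\mapsto F\Big(\sum a_\alpha e^{i\vartheta_\alpha}\Big)\qquad\text{and}\qquad\vartheta\mapsto\frac2{p+1}\Big|\sum a_\alpha e^{i\vartheta_\alpha}\Big|^{p+1}.
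\]
Let $H=\sum_{r\in\Gamma}P_r$, understood as an average over the subgroup of the torus which annihilates $\Gamma$. Then $\cF_\alpha=\partial_{\bar a_\alpha}H=\sum_{r\in\Gamma}F_{e_\alpha+r}$ is locally $C^{5/3}$. The amplitudes will solve
\begin{equation}\label{res}
iX_\alpha a_\alpha=K\cF_\alpha(a),\qquad X_\alpha=\partial_t+\nabla\phi_\alpha\cdot\nabla+\tfrac12\Delta\phi_\alpha .
\end{equation}
We record two properties.
\begin{enumerate}[label=(R\arabic*)]
\item $H$ is invariant under a rotation of $a_\cv$, of $a_\sw$, or of all the modes of one class together. Hence the profiles of $|a_\cv|$ and $|a_\sw|$ are constant in time, and $\cF_{l,j}=0$ for all $l$ wherever the whole class $j$ vanishes.
\item $F_\mu(a)=0$ if $\mu_\alpha\ne0$ and $a_\alpha=0$ for some $\alpha$. Hence wherever one class vanishes, $\cF_\alpha=\partial_{\bar a_\alpha}P_0$ for all $\alpha$. This is $a_\alpha$ times a real function of the moduli.
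\end{enumerate}

\section{The collision}\label{secColl}

We work in frame $n$, with the coordinates
\[
s=t-x_2/\nu,\qquad z=x_1-\kappa_{n+1}x_2,\qquad x'.
\]
For $\alpha\neq\cv$ the derivative along the \emph{straight rays} $x=y+t\bv_\alpha$ is $Y_\alpha=\partial_s+v_\alpha\partial_z$. On the straight rays of the cover, both $s$ and $z$ are constant. \emph{The modulus of the cover can therefore be any function of $(s,z)$.} By the choice of $\nu$, we have $y_1-\kappa_ny_2=z-v_\inn s$ for the mode $\inn$, and $y_1-\kappa_{n+1}y_2=z$ for the mode $\out$.

By Lemma~\ref{vel}~(\textit{iii}) there is $S=\poly$ such that $S|v_\alpha-v_{\alpha'}|\ge40N$ for distinct $\alpha,\alpha'\ne\cv$. Put $T=10S+10/\nu$. The straight tubes are
\[
\{|z-v_\alpha s|\le10N,\ |x'|\le3\}\quad(\alpha\ne\cv),\qquad\{|s|\le5S,\ |z|\le30NS,\ |x_3|\le9\}\quad(\alpha=\cv).
\]
The \emph{tube} $\Omega_\alpha$ is the union of the rays of $\phi_\alpha$ with the same labels. For $|t|\le T$ it differs from the straight tube by $O(B^{-c})$. The tubes other than $\Omega_\cv$ are disjoint where $|s|\ge S$, and all tubes are disjoint near $t=\pm T$. A set is \emph{well inside} a tube if its labels are at distance $\ipoly$ from the boundary.

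Let $\ell_n=1-4\sum_{n_0\le j<n}j^{-2}$. We denote by $\mathcal P_n$ the set of profiles $f$ such that:
\begin{itemize}
\item $f$ is supported in $\{|y_1-\kappa_ny_2|,|y'|\le2\}$, with $|f|\le2$ and $\|f\|_{C^{5/3}}\le\exp(\poly)$;
\item for $|y'|\le\ell_n$ one has $|f|=\varrho_n(y_1-\kappa_ny_2)$, with $\varrho_n\le1$ and $\|\varrho_n\|_{C^3}\le\poly$;
\item $f$ is a constant of modulus one on the \emph{plateau} $\{|y_1-\kappa_ny_2|,|y'|\le\ell_n\}$.
\end{itemize}
The exponents here are those produced by Lemma~\ref{model}. Finally let $A_0=20|\cA|$.

\begin{proposition}[Braking]\label{coll}
Let $f_n\in\mathcal P_n$. Let $\tilde f_n$ be equal to $f_ne^{-i\Theta|f_n|^{p-1}}$ up to a constant phase, where $\Theta$ is a constant with $|\Theta|\le B^C$. Then \eqref{res} has a solution on $|t|\le T$ such that:
\begin{enumerate}
\item the profile of $a_\inn(-T)$ is $\tilde f_n$, and the profile $f_{n+1}$ of $a_\out(T)$ belongs to $\mathcal P_{n+1}$;
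\item $\sum_{\alpha\ne\inn}\|a_\alpha(-T)\|_{L^2}^2\lesssim n^{-2}$, and $a_{l,0}(-T)=0$ for $l\ge1$;
\item $a_\alpha$ is supported well inside $\Omega_\alpha$ and $\|a_\alpha\|_{C^{5/3}}\le B^C$;
\item $|a_\alpha|\le3$ for $\alpha\ne\cv$, $\ |a_\cv|\le3A_0$, and $|a_\cv|\ge\frac34A_0$ at the points of the other tubes where $|s|\le\frac32S$;
\item class $j$ is supported in $\{|z-js|\le\ell_n-\frac m2+\frac{|s|}L,\ |x'|\le\ell_n-\frac m2\}$.
\end{enumerate}
\end{proposition}

By (\textit{v}), at least two of the classes $0,1,2$ vanish at each point outside the box
\[
\mathcal B=\{|s|\le3,\ |z|\le7,\ |x'|\le1\},
\]
which is well inside every tube.

\subsection{A controlled model} Let $\chi_\cv(s,z,x_3)$ be a cut-off equal to $1$ for $|s|\le2S$, $|z|\le10NS$, $|x_3|\le4$. Let $\chi_\sw(z-v_\sw s,x')$ be a cut-off equal to $1$ for $|z-v_\sw s|\le2$, $|x'|\le1$. Each is supported in the doubled box. We will take
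\begin{equation}\label{spect}
|a_\cv|=\epsilon_1A_0\chi_\cv,\qquad|a_\sw|=\epsilon_2m\chi_\sw,\qquad\epsilon_1,\epsilon_2\in[1,2].
\end{equation}
The mass of the cover is $O(A_0^2S^2\nu)$. We fix $\mathsf b$ so large that it is at most $m$.

For a function $P$ of these two moduli, $\langle P\rangle$ denotes its mean over the four values $(\epsilon_1,\epsilon_2)\in\{1,2\}^2$, and $[P]=P^{22}-P^{21}-P^{12}+P^{11}$ its mixed difference. Let $\cA'=\cA\setminus\{\cv,\sw\}$.

\begin{lemma}\label{model}
For a suitable $\mathsf a$, there exist controls $\Xi_l(s,z)$ supported in $\{0\le s\le\frac1L,\ |z|\le1\}$ with $\sum|\Xi_l|\le\frac1{64}$, a function $\chi(z-v_\sw s,x')\in[0,1]$, and a solution $a^*$ on $|t|\le T$ to
\begin{equation}\label{eqmodel}
iY_\alpha a_\alpha^*=K\partial_{\bar a_\alpha}\Big(\langle P_0\rangle+2\chi\Re\sum_{l=1}^L\Xi_l[P_{r_l}]\Big)(a^*),\qquad\alpha\in\cA',
\end{equation}
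with the following properties. The Lipschitz norms of $\Xi_l,\chi,a^*$ are at most $\exp(\poly)$, $\ |a_\alpha^*|\le2$, and $\chi\Xi_l=0$ for $|x'|\ge\ell_n-3m$. The profile of $a_\inn^*(-T)$ is $|f_n|$, and that of $a_\out^*(T)$ is in $\mathcal P_{n+1}$. At $t=-T$ the modes other than $\inn$ satisfy Proposition~\ref{coll}~(\textit{ii}), have $C^{5/3}$ norm $\exp(\poly)$, and are supported on straight rays which meet $\{s=0,\ |z|,|x'|\le\ell_n-m\}$.
\end{lemma}

\begin{proof}
\textit{Step 1: the coupling does not vanish.} For $|w|<|a_\cv|$, the mean over $\vartheta$ of $|a_\cv e^{i\vartheta}+w|^{p+1}$ is
\[
\sum_{k\ge0}\binom{(p+1)/2}{k}^2|a_\cv|^{p+1-2k}|w|^{2k}.
\]
No coefficient vanishes, because $1<\frac{p+1}2<2$. Take $w=\sum_{\alpha\ne\cv}a_\alpha e^{i\vartheta_\alpha}$. The Fourier coefficient of index $r_l$ of $|w|^{2k}$ is zero for $k<N+3$. For $k\ge N+3$ it is the product of
\[
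M_l=a_\out\bar a_\inn\prod_ja_{l,j}\bar a_{l-1,j}
\]
and a polynomial in the $|a_\alpha|^2$ with non-negative coefficients, which contains $|a_\sw|^2$ when $k=N+4$. All terms therefore contribute to the mixed difference with the same sign. Where $\chi_\cv=\chi_\sw=1$ and $|a_\alpha|\le3$ on $\cA'$, we obtain $[P_{r_l}]=M_lZ_l$, with $Z_l$ a smooth real function of the $|a_\alpha|^2$ and $|Z_l|\ge\ipoly$.

\textit{Step 2: the moduli.} We first prescribe moduli $\rho_\alpha(s,z)$. For $0\le l\le L$, let $\chi_l(z)\in[0,1]$ be a cut-off supported in $|z|\le\ell_n-m-2lm/L$ and equal to $1$ for $|z|\le\ell_n-m-(2l+1)m/L$. Put
\[
m_l=\frac{1-m}L+\Big(\frac{L+1}2-l\Big)L^{-3},\qquad\text{so that}\qquad m_{l-1}-m_l=L^{-3},\qquad\sum_{l=1}^Lm_l=1-m .
\]
For $l\ge1$, let $\eta_l(s)$ increase smoothly from $0$ to $1$ on $[(l-1)L^{-2},lL^{-2}]$, and set
\[
\varpi_l=m_l\,(\eta_l^2)'(s)\,\chi_l^2(z-v_{l,0}s)\ge0 .
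\]
Define $\rho_\alpha$ by $Y_\alpha\rho_\alpha^2=\sum_l(r_l)_\alpha\varpi_l$, with the following values at $s=0$, where $l\ge1$:
\[
\rho_\inn=\varrho_n,\qquad\rho_\out^2=m\chi_0^2,\qquad\rho_{0,j}^2=m_0\chi_0^2,\qquad\rho_{l,0}=0,\qquad\rho_{l,j}^2=L^{-3}\chi_0^2\quad(j\ge1).
\]
The integral of $\varpi_l$ along any ray is at most $m_l$, with equality if the ray stays where $\chi_l=1$. In each time window a ray moves by $O(NL^{-2})\ll m/L$. Hence a ray which meets the support of $\varpi_l$ started where $\chi_0=1$, and for $l\ge2$ it has collected exactly $m_{l-1}$ from $\varpi_{l-1}$.

It follows that every modulus which changes stays above $L^{-3/2}$ while it changes, with one exception: $\rho_{l,0}=\sqrt{m_l}\,\eta_l\chi_l$ during the $l$-th window. Thus the $\rho_\alpha\in[0,1]$ are well defined, with $C^3$ norm $\poly$. The final value $\varrho_{n+1}$ of $\rho_\out$ equals $1$ for $|z|\le\ell_n-4m=\ell_{n+1}$, and it does not depend on $f_n$.

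\textit{Step 3: the phases and the controls.} Write $\partial_{\bar a_\alpha}\langle P_0\rangle=E_\alpha a_\alpha$, where $E_\alpha$ is a real function of the moduli. For $|x'|\le\ell_n$, evaluate it at $\rho$, and set $a_\alpha=\rho_\alpha e^{i\psi_\alpha}$ with $Y_\alpha\psi_\alpha=-KE_\alpha$. We normalise by $\psi_\inn=-Ks$ at $s=-5S$, by $\psi_\out=-Ks$ at $s=5S$, and by $\psi_\alpha=0$ at $s=0$ for the other modes. Define
\[
\Xi_l=-\frac{i\varpi_l}{2KM_lZ_l}.
\]
In the $l$-th window $\varpi_l=2\rho_{l,0}Y_{l,0}\rho_{l,0}$, so the only vanishing factor of $M_l$ cancels. Hence $K|\Xi_l|\le\poly$, with an exponent depending only on $N$. We fix $\mathsf a$ so that $\sum|\Xi_l|\le\frac1{64}$. As $\Xi_lM_l$ is purely imaginary,
\[
\bar a_\alpha\,K\partial_{\bar a_\alpha}\big(2Z_l\Re(\Xi_lM_l)\big)=\tfrac i2(r_l)_\alpha\varpi_l .
\]
Therefore $a$ solves \eqref{eqmodel} with $\chi=1$. The factor $E_\alpha$ is smooth where $\chi_\cv=1$, and it is $C^{5/3}$ where $\rho_\alpha\ge L^{-3/2}$. Thus $\Xi_l\in C^{5/3}$. The function $a_\out$ solves along its rays an ordinary differential equation with $C^{5/3}$ coefficients, so it is $C^{5/3}$ too. All norms are at most $\exp(\poly)$.

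Multiplying $a_\inn$ and $a_\out$ by $e^{-iK(T+x_2/\nu)}$ gives another solution, with the same controls. Its $\inn$ mode equals $1$ on the old plateau at $t=-T$, and its $\out$ mode equals $e^{-2iKT}$ on the new plateau at $t=T$. Off the old plateau the phase of $a_\inn$ has no influence on the other modes. We may thus take the profile of $a_\inn(-T)$ equal to $|f_n|$.

\textit{Step 4: the edge in $x'$.} Multiply the values at $s=0$ of all modes of $\cA'$ except $\inn$ by a cut-off in $x'$, equal to $1$ for $|x'|\le\ell_n-2m$ and supported in $|x'|\le\ell_n-m$. Let $b(x')$ be smooth, equal to $-3$ for $|x'|\le\ell_n-4m$ and to $3$ for $|x'|\ge\ell_n-3m$. Let $\chi$ increase from $0$ to $1$ as $z-v_\sw s-b(x')$ goes from $0$ to $\varsigma$, where $\varsigma=\ipoly$ is small.

Let $a^*$ solve \eqref{eqmodel} with these values and with incoming profile $|f_n|$. For $s\le0$ the moduli are simply transported, so there is no compatibility issue. For $|x'|\le\ell_{n+1}$, $a^*$ is the solution of Step 3. For $|x'|\ge\ell_n-3m$ the controls do not act. In between, $z-v_\sw s$ decreases at rate at least $\frac12$ along all rays of $\cA'$. So $a^*$ is the solution of Step 3 until $\chi$ starts to decrease. It then changes by at most $\varsigma\poly\le1$, after which its moduli are transported. Hence $|a^*_\alpha|\le2$.

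The regularity bounds follow from Gronwall's lemma, since $K,T\le\poly$. The outgoing profile depends on $f_n$ only through $\varrho_n$, so the exponents do not deteriorate from one collision to the next.
\end{proof}

\subsection{Realisation of the controls}

\begin{proof}[Proof of Proposition~\ref{coll}]
By gauge invariance we may assume that $\tilde f_n=1$ on the plateau.

\textit{Step 1: the data.} For a large $\omega$, define the angles
\[
\vartheta_l=\omega^{l+1}(z-v_{l,1}s)\ \ (0\le l\le L),\quad\vartheta_*=\omega^{L+2}(z-v_\sw s),\quad\vartheta_\sw=\omega\vartheta_*,\quad\vartheta_\cv=\omega^{L+4}s,
\]
and the numbers in $[\frac14,\frac34]$
\[
q_1=\frac12+16\cos\vartheta_*\,\Re\sum_l\Xi_le^{i(\vartheta_{l-1}-\vartheta_l)},\qquad q_2=\frac12+\frac14\chi\cos\vartheta_* .
\]
Let $\mathsf e(\vartheta,q)\in[1,2]$ be smooth and periodic in $\vartheta$. We ask that it equals $2$ on a fraction $q$ of the period and $1$ on the rest, apart from transitions of length $\varsigma'$. In \eqref{spect} take $\epsilon_1=\mathsf e(\vartheta_\cv,q_1)$ and $\epsilon_2=\mathsf e(\vartheta_\sw,q_2)$. Each of the two moduli is then constant on its own straight rays, and so defines a profile. The parameters $1/\varsigma'$ and $\omega$ will be of size $\exp(\poly)$.

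Let $a^\omega$ be obtained from $a^*$ by multiplying $a^*_{l,1}$ by $e^{i\vartheta_l}$. For $\alpha\in\cA'\setminus\{\inn,\out\}$ we give $a_\alpha(-T)$ the profile of $a_\alpha^\omega(-T)$. We give $a_\inn(-T)$ the profile $\tilde f_n$. For the mode $\out$ we prescribe the \emph{final} profile, namely that of $a^*_\out(T)$.

\textit{Step 2: solving in a spacelike direction.} By (R1), the modes of $\cA'$ solve a closed system. We modify it in two ways. We truncate it radially in each variable for $|a_\alpha|\ge3$, so that it has Lipschitz constant $\poly$. We also replace $H$ by $P_0+\chi_*(H-P_0)$, where $\chi_*=1$ on $\mathcal B$ and $\chi_*$ is supported in $\{|s|\le4,|z|\le8,|x'|\le2\}$.

Integrate the equations along the rays, from $t=T$ for the mode $\out$ and from $t=-T$ for the others. The resulting map preserves the condition that $a_\alpha$ is supported on the rays which meet its data or the support of $\chi_*$. The function
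\begin{equation}\label{zeta}
\zeta=x_1-\tfrac12L^{-4}t
\end{equation}
increases at rate at least $\frac14L^{-4}$ along each of these paths of integration. Hence the map is a contraction for the norm $\sup e^{-\lambda\zeta}|a|$, for some $\lambda=\poly$. Since $|\zeta|\le\poly$ on the tubes, we get a unique solution. It depends on errors in the integral equations with Lipschitz constant $\exp(\poly)$ in $L^\infty$, uniformly in $\omega$ and $\varsigma'$.

The same weighted estimate applies to $\nabla a$, and to its H\"older quotients at distances below $1/\lambda$. This gives $\|a\|_{C^{5/3}}\le B^C$. We then obtain $a_\cv$ and $a_\sw$ by solving their scalar equations, with non-negative data at $t=-T$.

\textit{Step 3: the supports.} For $s\le-4$ the moduli are transported. By (R1), the support of class $j$ then propagates with speeds in $[j-\frac1L,j+\frac1L]$, up to $O(B^{-c})$. As $1/L\ll m$, this proves (\textit{v}). By (R2) the cut-off $\chi_*$ has no effect, and (\textit{iii}) holds.

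Moreover, on the support of $\chi_*$, class $0$ vanishes off the rays of the old plateau. By (R2), replacing $\tilde f_n$ by $|f_n|$ only changes the phase of $a_\inn$. We make this replacement in the last step.

\textit{Step 4: averaging.} We claim that $a^\omega$ almost solves the integral equations. Along a straight ray of a mode of $\cA'$, the angles are linear in $s$, with speeds $\omega^kn^{\pm O(1)}$ for distinct $k\ge1$. Over one period of the fastest angle, all other arguments change by at most $\poly/\omega$. We may therefore average over the angles one after the other, starting with the fastest. The total cost is $\exp(\poly)/(\varsigma'\omega)$. For the mode $(l,1)$ the angle $\vartheta_l$ is constant. This does not affect the average, because $\vartheta_0,\dots,\vartheta_L$ enter only through their differences.

Averaging $H(a^\omega)$ over $\vartheta_\cv$ and $\vartheta_\sw$ gives, up to $\varsigma'\poly$, a function which is affine in $q_1$ and in $q_2$. Its value at $(\frac12,\frac12)$ is $\langle H\rangle$ and its mixed derivative is $[H]$. Averaging over $\vartheta_*$ then leaves
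\[
\langle H\rangle+2\chi\,\Re\Big(\sum_l\Xi_le^{i(\vartheta_{l-1}-\vartheta_l)}\Big)[H].
\]
Now $H(a^\omega)=\sum_{r\in\Gamma}P_r(a^*)e^{i\sum r_{l,1}\vartheta_l}$, and $r\in\Gamma$ is determined by its entries $r_{l,1}$. The average over the $\vartheta_l$ is thus exactly the Hamiltonian of \eqref{eqmodel}. The same computation applies to the derivatives in $\bar a^*_\alpha$.

Finally, by \eqref{almost}, replacing straight rays by true rays costs $\exp(\poly)B^{-c}$. Choosing first $\varsigma'$ and then $\omega$, we deduce from Step 2 that $\sum_{\cA'}|a_\alpha-a^\omega_\alpha|\le m$. Hence the truncation is inactive, and (\textit{i}), (\textit{ii}), (\textit{iv}) follow from Lemma~\ref{model} and \eqref{spect}.
\end{proof}

\section{The approximate solution}\label{secApp}

Fix $n_1\ge n_0$. No estimate below depends on $n_1$. In the original variables we work on the union of the intervals
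\[
I_k=[t_k/2,\,t_{k+1}/2],\qquad n_0\le k\le n_1 .
\]
The $k$-th collision takes place inside $I_k$.

\subsection{Assembling the collisions} Choose $f_{n_0}\in\mathcal P_{n_0}$ of mass $2^d+O(1/n_0)$. We start the core as the beam with this profile and with phase $\phi_\inn$. By \eqref{beam}, a core with profile $f_n$ reaches the $n$-th collision with a profile $\tilde f_n$ as in Proposition~\ref{coll}. It leaves with profile $f_{n+1}$, and we iterate.

Each mode $\alpha\ne\out$ is continued for $t\ge T$ as an \emph{outgoing} beam. Each mode other than $\inn$ and $(l,0)$, $l\ge1$, is continued for $t\le-T$ as an \emph{incoming} beam. Incoming beams have $Q''\le\frac23$ and $\sigma|t|\le1$, so they do not focus. These beams, and the core which follows the collision, are said to belong to \emph{stage $n$}. The initial core belongs to stage $n_0$. Let $U$ be the sum of all beams and of the collision fields $\sum_\alpha a_\alpha e^{i\phi_\alpha/h}$.

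\begin{lemma}\label{sep}
At each time, the tubes of the beams are disjoint from each other and from those of the collision in progress. Moreover $\|U(t)\|_{L^\infty}^{p-1}\le B_k^C/t$ on $I_k$.
\end{lemma}

\begin{proof}
In frame $n$ and for $|t|\ge T$, the straight tubes are at distance $\ipoly|t|$ from each other. After the rotation $O_n^{-1}$, the true tubes differ from them by $\poly(\theta_n+\sigma|t|)$. This settles the case of two modes of the same collision.

We now measure positions from $x_*$. Note that $V_jt_j=R_{j+1}$. In frame $n$, a beam of stage $n$ other than the core lies within $\poly(1+|t|B^{1-\gamma})$ of $tO_n\bv$. Here $\bv=\bv_\alpha$ if it is outgoing, and $\bv=\bv_\alpha-\bv_\inn$ if it is incoming. Let $k<n$, and return to the original variables.
\begin{itemize}
\item If $t\le2t_k$, stage $k$ lies within distance $\poly R_{k+1}$. The incoming beams of stage $n$ are at distance at least $\ipoly R_{n+1}$.
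\item If $t\ge t_n/2$, stage $n$ lies within distance $\poly V_nt$. The outgoing beams of stage $k$ are at distance at least $\ipoly V_kt$.
\item If $2t_k\le t\le t_n/2$, the outgoing beams of stage $k$ lie in $\{x_2\ge\frac12\theta_k|x|\}$. The incoming beams of stage $n$ lie in $\{x_2\le2\theta_n|x|\}$, and $4\theta_n<\theta_k$.
\end{itemize}
Between the collisions $n-1$ and $n$ the core is a mode of both, and it lies within distance $\poly\min(R_n,V_{n-1}t)$. By the first two cases it misses the other stages. The last assertion now follows from \eqref{decay}.
\end{proof}

\subsection{Non-resonant terms}

\begin{lemma}\label{nonres}
In frame $n$ and for $|t|\le T$, let $U_n=\sum a_\alpha e^{i\phi_\alpha/h}$.
\begin{enumerate}
\item There is $\mathcal C$, supported in the tubes, with $|\mathcal C|\le B^Ch$ and
\[
KF(U_n)=K\sum\cF_\alpha(a)e^{i\phi_\alpha/h}+\cL\mathcal C+O_{L^2}(B^Ch^{5/6}).
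\]
\item Let $b_\alpha$ be supported in $\Omega_\alpha$, with $\|b\|_{L^2}+h^{1/2}\|\nabla_{t,x}b\|_{L^2}+h\|\nabla^2b\|_{L^2}\le1$. There is $\mathcal C$, linear in $b$, with $|\mathcal C|\le B^Ch|b|$ and
\[
K\,DF(U_n)\sum b_\alpha e^{i\phi_\alpha/h}=K\sum\big(D\cF_\alpha(a)b\big)e^{i\phi_\alpha/h}+\cL\mathcal C+O_{L^2}(B^Ch^{1/72}).
\]
\end{enumerate}
In both cases $\mathcal C$ vanishes near $t=\pm T$.
\end{lemma}

\begin{proof}
Expand $F(U_n)=\sum F_\mu(a)e^{i\mu\cdot\phi/h}$. By Proposition~\ref{coll}~(\textit{iv}) there are two kinds of points.

At points of the first kind the cover is at least five times larger than the sum of the other moduli. Then $F(\sum a_\alpha e^{i\vartheta_\alpha})$ extends holomorphically to $|\Im\vartheta_\alpha|\le\frac14$, and $|F_\mu|+|DF_\mu|\le\poly e^{-|\mu|/4}$. The terms with $|\mu|>e^n$ contribute $O(h)$. For the remaining resonant $\mu\in e_\alpha+\Gamma$, \eqref{almost} lets us replace $\mu\cdot\phi$ by $\phi_\alpha$, at total cost $O(h)$.

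Points of the second kind lie in at most one tube $\Omega_\alpha$ with $\alpha\neq\cv$. Only the indices $\mu=e_\cv+j(e_\alpha-e_\cv)$ occur there, and they are resonant only for $j\in\{0,1\}$. Since $F\in C^{5/3}$, the terms with $|j|>j_*$ contribute at most $\poly j_*^{-7/6}$ in (\textit{i}), and $\poly j_*^{-1/6}$ in (\textit{ii}).

Let $\mathcal Z$ be the set of the non-resonant indices that we have kept, in either case. It has at most $Bj_*$ elements, and $\sum_{\mathcal Z}|\mu|^{-1}\le B$. For any amplitude $f$,
\[
\cL\big(fe^{i\mu\cdot\phi/h}\big)=\Big(-\frac{D_\mu}hf+i\big(\partial_t+\nabla(\mu\cdot\phi)\cdot\nabla+\tfrac12\Delta(\mu\cdot\phi)\big)f+\frac h2\Delta f\Big)e^{i\mu\cdot\phi/h},
\]
where $2D_\mu=|\sum\mu_\alpha\nabla\phi_\alpha|^2-\sum\mu_\alpha|\nabla\phi_\alpha|^2$. For the indices of the second case, $2D_\mu=j(j-1)|\nabla\phi_\alpha-\nabla\phi_\cv|^2$. With Lemma~\ref{vel}~(\textit{iv}) and \eqref{almost}, this gives $|D_\mu|\ge|\mu|^2/B$ on $\mathcal Z$.

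In (\textit{i}) take $j_*=h^{-3/4}$, and let $\tilde F_\mu$ be $F_\mu(a)$ mollified in $x$ at scale $h$. Put
\[
\mathcal C=-K\sum_{\mu\in\mathcal Z}\frac h{D_\mu}\tilde F_\mu e^{i\mu\cdot\phi/h}.
\]
Up to factors $B^C$, the tail costs $h^{7/8}$, the mollification costs $j_*h^{5/3}=h^{11/12}$, and the other terms of the identity cost $h$.

In (\textit{ii}) take $j_*=h^{-1/12}$, mollify the $C^{2/3}$ coefficients $DF_\mu(a)$ in $(t,x)$ at scale $h^{1/4}$, and use the same formula. The three errors are now $h^{1/72}$, $\ j_*h^{1/6}=h^{1/12}$ and $h^{1/2}$. Near $t=\pm T$ the tubes are disjoint, so no non-resonant term is present.
\end{proof}

\subsection{The error of the approximate solution} In Section~\ref{secLin} we shall need to modify each outgoing beam once, long after its collision. Let $C_*$ and $k_0$ be constants depending only on $d$ and $p$. To each outgoing beam of a stage $n\le n_1-k_0$ we attach the time $t_n^*=t_{n+k_0}/2$ and a profile $g$. We require $g$ to be supported in a fixed set well inside the tube, and
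\begin{equation}\label{gbound}
\|\nabla^jg\|_{L^2}\le B_n^{C_*}\delta_nh_n^{-j/2},\qquad0\le j\le3 .
\end{equation}
These families $g$ form a convex set $\mathcal G$, which is compact in $H^2$. Source terms are measured by
\[
\|\cR\|_{\mathcal N}=\sup_k\delta_k^{-1}\|\cR\|_{L^1(I_k,L^2)}.
\]

\begin{lemma}\label{approx}
Let $k_0$ be large in terms of $C_*$. For $g\in\mathcal G$ there is a function $U_g$, continuous in time except for the jumps $\cU g$ at the times $t_n^*$, such that:
\begin{enumerate}
\item away from these times, $\mathcal E_g=(i\partial_t+\frac12\Delta)U_g-F(U_g)$ satisfies $\|\mathcal E_g\|_{\mathcal N}\le\frac12$;
\item $\int_{I_k}\|U_g-U\|_{L^\infty}^{p-1}\,dt\le R_k^{-c}$ and $\|U_g-U\|_{L^\infty L^2}\le R_{n_0}^{-c}$;
\item at the final time, $\|U_g\|_{H^1}\lesssim1$.
\end{enumerate}
Both $U_g$ and $\mathcal E_g$ depend continuously on $g$.
\end{lemma}

\begin{proof}
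At time $t_n^*$ add $g$ to the profile, and let the sum evolve by \eqref{beam}. By \eqref{gbound} and \eqref{threshold}, $\|g\|_{L^\infty}\le B^Ch^{1/20}$. Let $\Delta_w$ denote the difference operator of step $w$, and
\[
\|f\|_*=\|f\|_{L^2}+\sup_w|w|^{-5/3}\|\Delta_w^2f\|_{L^2}.
\]
For $\Phi\in C^{5/3}$, Taylor's formula gives $\|\Delta_w^2\Phi(f)\|_{L^2}\lesssim\|\Phi\|_{C^{5/3}}\big(\|\Delta^2_wf\|_{L^2}+\|\Delta_wf\|_{L^{10/3}}^{5/3}\big)$. By interpolation and \eqref{threshold}, $\|g\|_*+\|\nabla g\|_{L^{10/3}}^{5/3}\le B^C\delta h^{-5/6}$. Hence the profile of each beam satisfies
\[
\|f(t)\|_*+\jt^\gamma\|\partial_tf(t)\|_*\le B^C\mathsf M,
\]
where $\mathsf M=1$ before the modification and $\mathsf M=\delta h^{-5/6}$ after it.

Let $f^\sharp$ be $f$ mollified at scale $\lambda=(h/\jt)^{1/2}$. By \eqref{decay}, the error of $\cU f^\sharp$ in $L^2$ is at most
\begin{equation}\label{beamerr}
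B^C\mathsf M\big(|\dot\lambda|\lambda^{2/3}+h\jt^{-2}\lambda^{-1/3}+\jt^{-\gamma}\lambda^{5/3}\big)\le B^C\mathsf Mh^{5/6}\jt^{-11/6}.
\end{equation}
To make the jump exactly $g$, we also add $g-g^\sharp$ at time $t_n^*$, and switch this term off smoothly while $t$ doubles. Its error obeys \eqref{beamerr} too. For the core we let $\lambda$ interpolate between its values at the two adjacent collisions, which costs a factor $B^C$.

During a collision we mollify each profile in the same way, and add the corrector of Lemma~\ref{nonres}~(\textit{i}). By \eqref{res} the error is $B^Ch^{5/6}$. This defines $U_g$. By Lemma~\ref{sep} the different pieces do not interact.

We now estimate the error on $I_k$. A stage $n\ge k$ contributes $B_n^Ch_n^{1/30}\delta_n$. If $n<k$, the time in frame $n$ is at least $R_k/R_n$ on $I_k$, and $\delta_n\le(R_k/R_n)^{4/5}\delta_k$. By \eqref{beamerr}, stage $n$ then contributes at most
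\[
B_n^Ch_n^{1/30}\delta_k\quad\text{if }k<n+k_0,\qquad B_n^C(R_k/R_n)^{-1/30}\delta_k\le B_n^{C-k_0/30}\delta_k\quad\text{otherwise}.
\]
Here $C$ does not depend on $k_0$. Summing over $n$ gives (\textit{i}).

The profiles of stage $n$ have been changed by at most $B^Ch^{1/20}$, in $L^2$ and in $L^\infty$. By \eqref{decay} this stage contributes at most $h_n^c\min(1,(R_k/R_n)^{1-\gamma})$ to the integral in (\textit{ii}), which proves (\textit{ii}). Finally, in the original variables, the gradient of stage $n$ at the final time is $O(\poly V_n+B_n^C/R_n)$ in $L^2$. This gives (\textit{iii}).
\end{proof}

\section{The linearised equation}\label{secLin}

We now construct an approximate right inverse for the operator linearised at $U$. No initial condition is imposed, and this freedom is what stops the losses from accumulating.

\begin{proposition}\label{lin}
There is $C_*$ such that the following holds for every large $k_0$, once $\varepsilon$ is small. There is a bounded real-linear map $\cR\mapsto(w,g,\mathcal E)$ such that
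\[
(i\partial_t+\tfrac12\Delta)w-DF(U)w=\cR+\mathcal E,
\]
except for jumps $-\cU g$ at the times $t_n^*$. If $\|\cR\|_{\mathcal N}\le1$, then $g\in\mathcal G$, $\ \|\mathcal E\|_{\mathcal N}\le\frac14$, $\ \|w\|_{H^1}\le1$ at the final time, and
\begin{equation}\label{wbound}
\|w\|_{L^\infty(I_k,L^2)}\le B_k^C\delta_k,\qquad\|w\|^p_{L^p(I_k,L^{2p})}\le h_k^c\delta_k .
\end{equation}
\end{proposition}

\begin{proof}
Let $\|\cR\|_{\mathcal N}\le1$. A beam of stage $n$ is called \emph{active} on $I_k$ if $|k-n|\le k_1$. We choose $k_1=k_1(d,p)$ so that $\int\|\text{beam}\|_{L^\infty}^{p-1}\,dt\le B_n^{-1}$ over the times at which it is not active. This is possible by \eqref{decay} for late times, and because $t_{n-k_1}\le B_n^{1-k_1/2}\tau_n$ for early times. We take $k_0>k_1$. In frame $n$ the active period has length at most $B^C$, and during it $K|DF(U)|\le B^C$ everywhere, by Lemma~\ref{sep}.

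Consider a beam \eqref{beam}. Let $W_1$ and $W_2$ be $|f_0|^{p-1}$ and $|f_0|^{p-3}f_0^2$ mollified at scale $h^{1/4}$, so that $|W_2|\le W_1$. Up to an operator of norm $B^Ch^{1/6}\jt^{-\gamma}$, the potential of this beam acts on profiles by
\begin{equation}\label{pot}
f\mapsto\frac{p+1}2\dot\Theta W_1f+W\bar f,\qquad W=\frac{p-1}2\dot\Theta W_2e^{-2i\Theta W_1}.
\end{equation}
Each $y$-derivative of these coefficients costs at most $h^{-1/3}$. Let $\Lambda=B^{C_1}h^{-1/2}$, with $C_1$ chosen below. Let $\Pi$ and $\Pi'$ be smooth radial Fourier cut-offs at frequencies $\Lambda$ and $B\Lambda$.

\medskip
\textit{Step 1: high frequencies, backward in time.} Let $w_0$ vanish at the final time and solve
\[
(i\partial_t+\tfrac12\Delta)w_0-DF(U)w_0=\cR-\sum_{\text{active beams}}\cU E,\qquad E=W\,\overline{\Pi\,\cU^{-1}w_0}.
\]
Each term of the sum is written in the frame of its beam. This is a bounded linear perturbation of the free equation. We claim that
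\begin{equation}\label{w0}
\|w_0\|_{L^\infty(I_k,L^2)}\le B_k\delta_k .
\end{equation}

Compute the derivative of $\|w_0\|_{L^2}^2$ on $I_k$. Real potentials do not contribute. The collision, the inactive beams and the errors in \eqref{pot} contribute $\|w_0\|^2_{L^2}$ times a function of integral $k^{O(1)}$. Apart from $\cR$, there remains for each active beam the term
\begin{equation}\label{bad}
-2\Im\int\overline W\,f\,(1-\Pi)f\,dy,\qquad f=\cU^{-1}w_0 .
\end{equation}
Let $\mathcal T$ be the pseudodifferential operator with symbol $\overline W(1-\Pi(\xi))/(h\,G\xi\cdot\xi)$. The Calder\'on--Vaillancourt theorem and the composition formula give
\[
\|\mathcal T\|+\|\partial_t\mathcal T\|\le\frac{B^C}{h\Lambda^2}=B^{C-2C_1},\qquad\big\|h(A\mathcal T+\mathcal TA)-\overline W(1-\Pi)\big\|\le\frac{B^C}{h^{1/3}\Lambda}\le B^Ch^{1/6},
\]
with $C$ independent of $C_1$. Now $A$ is real and symmetric, and $i\partial_tf=hAf+\cU^{-1}\cR+O_{L^2}(B^C\|f\|_{L^2})$. Hence the derivative of $2\Re\int f\,\mathcal Tf\,dy$ cancels \eqref{bad}, up to
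\[
B^{C}(B^{-2C_1}+h^{1/6})\|f\|_{L^2}\big(\|f\|_{L^2}+\|\cR\|_{L^2}\big).
\]
We fix $C_1$ large, and add these quadratic forms to $\|w_0\|_{L^2}^2$. The sum is equivalent to $\|w_0\|_{L^2}^2$, and Gronwall's lemma yields
\[
\|w_0\|_{L^\infty(I_k,L^2)}\le\exp(k^{O(1)})\big(\|w_0(t_{k+1}/2)\|_{L^2}+\delta_k\big).
\]
As $\delta_{k+1}\le B_k^{-c}\delta_k$, a descending induction bounds the left side by $2\exp(k^{O(1)})\delta_k$. This proves \eqref{w0}.

It remains to solve the equation with the sources $\cU E$. They have low frequency. In terms of
\[
\|b\|_\Lambda=\sum_{j\le N+2}\Lambda^{-j}\|\nabla^jb\|_{L^2},
\]
each source of stage $n$ satisfies $\int\|E\|_\Lambda\,dt\le B_n^C\delta_n$.

\medskip
\textit{Step 2: low frequencies along a beam.} We look for a profile $b=e^{-i\Theta W_1}b'$, where
\begin{equation}\label{bog}
i\partial_tb'=(\mathbf A+\mathbf M)b'+e^{i\Theta W_1}E,
\end{equation}
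\[
\mathbf A=-\frac h2\Pi'\nabla\cdot G\nabla\Pi',\qquad\mathbf Mb'=\frac{p-1}2\dot\Theta\,(W_1b'+W_2\overline{b'}).
\]
The operators $\mathbf A$ and $\mathbf M$ have norm at most $B^C$. They are symmetric and \emph{non-negative} for the real scalar product. This is where the defocusing sign is used.

For a solution of the homogeneous equation, let $\mathcal H=\langle(\mathbf A+\mathbf M)b',b'\rangle+\epsilon_0\|b'\|_{L^2}^2$. The logarithmic time derivatives of $G$ and $\dot\Theta$ are bounded by $C/\jt$. Also $\|\mathbf Mb'\|_{L^2}^2\le\|\mathbf M\|\langle\mathbf Mb',b'\rangle$. Therefore
\[
|\dot{\mathcal H}|\le\frac C\jt\mathcal H+2\epsilon_0\|\mathbf Mb'\|_{L^2}\|b'\|_{L^2}\le\Big(\frac C\jt+\sqrt{\epsilon_0\|\mathbf M\|}\Big)\mathcal H .
\]
Take for $\epsilon_0$ a large negative power of $B$. It follows that the propagator of \eqref{bog} has norm at most $B^C$ on $L^2$ during the active period, in both time directions. Outside this period $\int\|\mathbf M\|\,dt\lesssim1$, so the bound holds on the whole lifetime of the beam.

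The commutators of $\Lambda^{-j}\nabla^j$ with $\mathbf A+\mathbf M$ are $O(B^Ch^{1/6}\jt^{-\gamma}\|b'\|_\Lambda)$. The same bound therefore holds for $\|\cdot\|_\Lambda$.

Finally, multiply $b$ by a cut-off in $y$ supported well inside the tube. We take it equal to $1$ on the supports of the data and of $W_1$. Then $\cU b$ solves the linearised equation with source $\cU E$, up to $B^Ch^{1/6}\sup\|b\|_\Lambda$ in $L^1L^2$. Indeed, the errors come from \eqref{pot}, from the commutators of $\mathbf A$ with the cut-off and with $e^{i\Theta W_1}$, and from $hA-\mathbf A$. The last one is $O(B^Ch\jt^{-2}\|b\|_\Lambda)$, because $B^{-N}\le h$.

\medskip
\textit{Step 3: low frequencies in a collision.} Let $\mathbf C$ be $D\cF(a)$ mollified in $x$ at scale $h^{1/4}$. On $|t|\le T$ consider
\begin{equation}\label{lincoll}
iX_\alpha b_\alpha+\frac h2\Pi'\Delta b_\alpha=K\sum_{\alpha'}\mathbf C_{\alpha\alpha'}b_{\alpha'},\qquad b_\alpha(-T)\text{ given for }\alpha\ne\out,\qquad b_\out(T)=0 .
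\end{equation}
Far from the tubes we replace the field $\nabla\phi_\alpha$ by $\bv_\alpha$.

Let $\tilde\zeta$ be a smooth non-decreasing function of the variable \eqref{zeta}, bounded by $\poly$ and equal to $\zeta$ on the tubes. Let $\varphi=e^{-\lambda\tilde\zeta}$ with $\lambda=\poly$. The commutator of $\varphi$ with $h\Pi'\Delta$ is $O(B^Ch^{1/2})$. If $\mathsf f_\alpha$ denotes the right side of \eqref{lincoll} and $\Omega=\bigcup\Omega_\alpha$, then
\[
\pm\frac d{dt}\|\varphi b_\alpha\|_{L^2}^2\le-\frac{\lambda}{2L^4}\|\varphi b_\alpha\|_{L^2(\Omega)}^2+2\|\varphi b_\alpha\|_{L^2(\Omega)}\|\varphi\mathsf f_\alpha\|_{L^2}+h^c\|\varphi b_\alpha\|_{L^2}^2 .
\]
The sign is $-$ for $\alpha=\out$ and $+$ otherwise. Since $K|\mathbf C|\le\poly$, for $\lambda$ large the problem is solved by a contraction in $L^2(\Omega,\varphi^2dxdt)$. The solution is bounded in $L^\infty L^2$ by $\exp(\poly)$ times its data. The commutators of $\Lambda^{-j}\nabla^j$ with the system are $O(B^{-c}\|b\|_\Lambda)$, so the same holds for $\|\cdot\|_\Lambda$.

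For $\alpha\ne\alpha'$, the argument of (R2) shows that the entry $(\alpha,\alpha')$ of $D\cF(a)$ vanishes unless $a_\alpha a_{\alpha'}\ne0$, or at most one class vanishes. The second case occurs only in $\mathcal B$. We multiply $b_\alpha$ by a cut-off which is constant on rays and supported well inside $\Omega_\alpha$. We take it equal to $1$ near $\mathcal B$ and near the supports of $a_\alpha$ and of the data. These cut-offs commute with $\mathbf C$.

By Lemma~\ref{nonres}~(\textit{ii}), the function $\sum b_\alpha e^{i\phi_\alpha/h}+\mathcal C$ then solves the homogeneous linearised equation, up to $B^Ch^{1/72}\sup\|b\|_\Lambda$.

\medskip
\textit{Step 4: conclusion.} For each $n$ we proceed in the following order.
\begin{itemize}
\item We apply Step 2 forward in time, \emph{with zero data}, to the core which precedes the $n$-th collision and to the incoming beams other than $\out$.
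\item We solve \eqref{lincoll} with the resulting data, and with zero data for the modes $(l,0)$, $l\ge1$.
\item We continue the solution by Step 2, forward along the outgoing beams and backward along the incoming beam $\out$.
\end{itemize}
Since $b_\out(T)=0$, the zero data for the next core are consistent. Thus nothing is passed from one collision to the next, and all these pieces satisfy $\|b\|_\Lambda\le B_n^C\delta_n$, with $C$ independent of $k_0$.

On the outgoing beams we stop at time $t_n^*$, and we call $g$ the profile reached. This defines $C_*$. Let $w$ be the sum of $w_0$ and all the pieces.

The pieces attached to the $n$-th collision live on intervals $I_k$ with $k<n+k_0$, where $\delta_n\le B_n^{2k_0}\delta_k$. Their total error is $B_n^Ch_n^{1/72}\delta_n$. This gives the bound on $\mathcal E$, and the first bound in \eqref{wbound}.

For the second bound, the pair $(\frac{2p}\gamma,2p)$ is Strichartz admissible and $p\le\frac{2p}{\gamma}$. In frame $k$, the Strichartz estimates and \eqref{w0} give
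\[
\|w_0\|_{L^pL^{2p}}^p\le B^Ch^{-\gamma/2}\delta^p=B^C\delta\,(\delta h^{-d/4})^{p-1}.
\]
Each low frequency piece obeys the same bound in its own frame, since $\|b\|_{L^\infty}\lesssim\Lambda^{d/2}\|b\|_\Lambda$. We conclude by \eqref{threshold}. At the final time $w_0=0$, and the other pieces are small in $H^1$ because $\Lambda/R_n\le1$ and the velocities are bounded.
\end{proof}

\section{Proof of the main theorem}\label{secEnd}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $C_*$ from Proposition~\ref{lin}, and then $k_0$ from Lemma~\ref{approx}. Then take $\varepsilon$ small, with in particular $(1+\varepsilon)^2<\beta\gamma$.

\textit{An exact solution up to time $t_{n_1+1}/2$.} For $g\in\mathcal G$ and $\|\cR\|_{\mathcal N}\le1$, let $w$ and $\mathcal E$ be associated with $\cR$ by Proposition~\ref{lin}, and set
\[
\Phi_g(\cR)=F(U_g+w)-F(U_g)-DF(U)w-\mathcal E-\mathcal E_g .
\]
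Since $1<p<3$, for $0<\epsilon_0<1$ we have
\[
|DF(z+z')-DF(z)|\le\epsilon_0|z|^{p-1}+C\epsilon_0^{-1}|z'|^{p-1}.
\]
Hence, if $w$ is replaced by $\tilde w$, the sum of the first three terms of $\Phi_g$ changes by at most
\[
\Big(\epsilon_0|U|^{p-1}+C\epsilon_0^{-1}\big(|U_g-U|^{p-1}+|w|^{p-1}+|\tilde w|^{p-1}\big)\Big)|w-\tilde w| .
\]
By Lemma~\ref{sep}, Lemma~\ref{approx}~(\textit{ii}) and \eqref{wbound}, the norm of this expression in $L^1(I_k,L^2)$ is at most
\[
B_k^C\big(\epsilon_0+\epsilon_0^{-1}h_k^{c}\big)\,\delta_k\|\cR-\tilde\cR\|_{\mathcal N}.
\]
We take $\epsilon_0=h_k^{c/2}$. Then $\Phi_g$ is $\frac12$-Lipschitz, and $\|\Phi_g(0)\|_{\mathcal N}\le\frac12$. It has a unique fixed point $\cR_g$ in the unit ball, which depends continuously on $g$.

Proposition~\ref{lin} associates with $\cR_g$ a new element of $\mathcal G$. By Schauder's theorem this continuous map of $\mathcal G$ has a fixed point $g$. For this $g$ the jumps of $U_g$ and $w$ cancel. Thus $u=U_g+w$ is continuous in $L^2$, satisfies $F(u)\in L^1L^2$, and solves the equation.

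At the final time $u$ is bounded in $H^1$. By uniqueness in Strichartz spaces it is the $H^1$ solution with these data. By the conservation laws it is bounded in $H^1$ at all times, uniformly in $n_1$. Moreover $\|u-U\|_{L^\infty L^2}=o(1)$. Here and below $o(1)$ refers to $n_0\to\infty$, and is uniform in $n_1$.

\textit{Location of the mass.} By Proposition~\ref{coll}~(\textit{ii}), the mass of $u$ is $2^d+o(1)$. The core has mass at least $(2\ell_n)^d=2^d-o(1)$. During a collision the other beams keep their mass, so the collision field also has mass at least $2^d-o(1)$.

For $t\in I_n$, the core and the collision lie in the ball $|x|\le CR_{n+2}$, since $|x_*(t)|\lesssim\sum_{j\le n+1}V_jt_j$. Also $t\ge R_n^\gamma$. Therefore
\begin{equation}\label{final}
\int_{|x|\le Ct^{(1+\varepsilon)^2/\gamma}}|u(t,x)|^2\,dx\ge2^d-o(1),\qquad\frac{t_{n_0}}2\le t\le\frac{t_{n_1+1}}2 .
\end{equation}

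\textit{Passing to the limit.} Fix $n_0$ large and let $n_1\to\infty$. The solutions are bounded in $L^\infty H^1$, and their time derivatives are bounded in $L^\infty H^{-1}$. A subsequence converges in $L^2_{\rm loc}$, locally uniformly in time, to an $H^1$ solution. The limit has mass at most $2^d+o(1)$, and it satisfies \eqref{final} for all $t\ge t_{n_0}/2$. After a translation in time this gives \eqref{trapped}.

Since $p<1+\frac4d$, the scaling with $\lambda\to0$ makes the $H^1$ norm as small as we wish. It preserves \eqref{trapped}, because $(1+\varepsilon)^2/\gamma<\beta$.

Finally, $\|e^{it\Delta}u_+\|_{L^2(|x|\le t^\beta)}\to0$ for every $u_+\in L^2$, by the dispersive estimate and density. The last assertion of the theorem follows.
\end{proof}

\appendix
\section{Choice of the velocities}\label{appVel}

\begin{proof}[Proof of Lemma~\ref{vel}]
We choose the velocities at random. Take $v_\inn$, $v_\sw$, $\kappa_{n+1}$ independent and uniform in their intervals. For $i=1,2$ take $\mathsf s_i$ uniform in $\sum_{j=0}^{N+1}j^i+[0,L^{-4}]$. Given these, choose the levels $(v_{l,j})_j$ independently. Level $l$ is uniform on the part of the sphere
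\[
\sum_jv_j=\mathsf s_1+lv_\inn,\qquad\sum_jv_j^2=\mathsf s_2+lv_\inn^2
\]
where (\textit{i}) holds. This part has measure at least $\ipoly$. Indeed, one may prescribe $v_0,v_3,\dots,v_{N+1}$ in intervals of length $L^{-4}$, and solve for $(v_1,v_2)=(1,2)+O(L^{-3})$.

Properties (\textit{i}) and (\textit{ii}) hold by construction. Each coordinate $v_{l,j}$ has conditional density at most $\poly$, so (\textit{iii}) holds with probability at least $\frac12$. The variable $v_\cv$ also has conditional density at most $\poly$, and $\nu=(v_\cv-v_\inn)/\kappa_n$.

Let $D$ be the expression in (\textit{iv}). There are $\exp(\poly)$ vectors $\mu$ to consider. It is thus enough to show that
\begin{equation}\label{small}
\mathbb P(|D|\le\epsilon_0)\le\exp(\poly)\,\epsilon_0^{1/4}
\end{equation}
for each non-resonant $\mu$.

\textit{Case 1: $\mu_\cv\notin\{0,1\}$.} Then $D$ is a quadratic polynomial in $v_\cv$ with leading coefficient at least $2$, and \eqref{small} follows.

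\textit{Case 2: the restriction $(k_j)$ of $\mu$ to some level is neither constant, nor a constant plus a basis vector.} On the sphere of this level, $D$ is a polynomial of degree two. Its quadratic part is $(\sum k_jy_j)^2-\sum k_jy_j^2$, restricted to $\sum y_j=0$.

Suppose that this form were a multiple of $|y|^2$. Polarising, we would get $(k_i-k_{i'})(k_j-k_{j'})=0$ for all distinct $i,i',j,j'$. All the $k_j$ but one would then be equal. If the remaining entry exceeds the others by $k$, the form is $(k^2-k)y_j^2$ plus a multiple of $|y|^2$. This forces $k\in\{0,1\}$, which is excluded.

As the $k_j$ are integers, the component of $D$ on the spherical harmonics of degree two is therefore bounded below in terms of $N$. So is $\max|D|$. On each great circle through a maximum point, $D$ is a trigonometric polynomial of degree two. Hence $\{|D|\le\epsilon_0\}$ has measure $O(\epsilon_0^{1/4})$, and \eqref{small} follows.

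\textit{Case 3: the remaining vectors.} By (\textit{ii}), adding an element of $\Gamma$ to $\mu$ does not change $D$. We may thus assume that the constant part of $\mu$ vanishes on all levels $l\ge1$, and equals some $k$ on level $0$. Then
\[
D=\Big(k\mathsf s_1+\sum_ik_iv_i\Big)^2-k\mathsf s_2-\sum_ik_iv_i^2,\qquad k_i\in\mathbb Z,
\]
where the $v_i$ are $v_\inn$, $v_\sw$, $v_\cv$ and at most one velocity of each level. The variables $(\mathsf s_1,\mathsf s_2,v_i)$ are bounded, with joint density at most $\exp(\poly)$.

If this polynomial is zero, then $k=0$, $\ k_i^2=k_i$, and $k_ik_{i'}=0$ for $i\ne i'$. Since $\sum\mu_\alpha=1$, this means that $\mu$ is resonant. Otherwise $D$ is a non-zero polynomial of degree at most two with integer coefficients. Either it is a non-zero constant, or one of its first or second derivatives, along a coordinate axis or the sum of two axes, is a non-zero integer. In both cases \eqref{small} follows.
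\end{proof}

\end{document}
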